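\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\les}{\leq_\sigma}
\newcommand{\restrict}{\upharpoonright}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\st}{st}

\begin{document}

\title[Commuting subfields and discontinuous homomorphisms]
{Commuting subfields, I-favorable posets, and discontinuous homomorphisms}
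\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a cardinal $\kappa=\kappa^{\aleph_0}$, we construct a ccc poset forcing that $2^{\aleph_0}=\kappa$ and that, for every infinite compact Hausdorff space $X$, there is a discontinuous homomorphism from $C(X)$ into a Banach algebra. Thus, the existence of such homomorphisms puts no bound on the continuum. Earlier constructions reached $\aleph_1$ (Dales and Esterle), $\aleph_2$ (Woodin), and $\aleph_3$ (Dumas).

In place of a well-ordered chain of subfields of an ultrapower, we use a commuting family of finitely generated extensions of a real closed field. Commutation makes the natural poset for adding a homomorphism I-favorable, and I-favorability allows the construction to be iterated.
\end{abstract}

\maketitle

\subsection*{Outline}
Section~\ref{secintro} recalls Kaplansky's problem, states the main theorem, and introduces an analog for ordered fields of the $\aleph_1$-subalgebras of a Boolean algebra.

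Section~\ref{sechom} studies spaces of homomorphisms from valuation rings into the Volterra algebra. We show there that restriction maps are open and that independent subfields commute. No forcing is involved.

Section~\ref{secforce} turns these two facts into an I-favorable poset that extends a given homomorphism. It also shows that I-favorable posets do little damage to a saturated field.

Section~\ref{secmain} iterates the poset $\om_1$ times and passes to a complete suborder to prove the main theorem. Section~\ref{secquestions} lists some questions.

\section{Norms, fields, and cuts}\label{secintro}

\subsection{Kaplansky's problem}
Kaplansky \cite{kapnorm} proved that every algebra norm on $C(X)$ dominates the uniform norm. Whether every such norm is equivalent to the uniform norm became known as Kaplansky's problem. Equivalently, is every homomorphism from $C(X)$ into a Banach algebra continuous?

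Assuming CH, Dales \cite{dales} and Esterle \cite{esterle} constructed discontinuous homomorphisms for every infinite compact Hausdorff $X$. Solovay and Woodin showed that consistently there are none; see \cite{dw}. Woodin \cite{woodin} then found discontinuous homomorphisms in the model obtained by adding $\aleph_2$ Cohen reals to a model of CH. This raised the problem of how large the continuum can be in their presence. Dumas \cite{dumas} reached $2^{\aleph_0}=\aleph_3$ using a simplified gap-$2$ morass. To our knowledge, no larger value has been obtained. We obtain every possible value.

\begin{defn}\
\begin{itemize}
\item The \emph{Volterra algebra} $A$ is the real Banach space $L^1[0,1]$ with product $(fg)(x)=\int_0^xf(x-y)g(y)\,dy$. Its unitization is $A^\#=\R\oplus A$, with norm $\|r+a\|=|r|+\|a\|$.
\item Given an ordered field $F$, let $\OO_F$ be its ring of finite elements, $\mm_F$ its ideal of infinitesimals, and $\st\colon\OO_F\to\R$ the standard part map. Let $v$ be the valuation with ring $\OO_F$, so that $v(x)>0$ iff $x\in\mm_F$.
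\end{itemize}
\end{defn}

\begin{thm}[Main Theorem]\label{mainthm}
Given an infinite cardinal $\ka=\ka^{\aleph_0}$, some ccc poset forces the following.
\begin{enumerate}
\item $2^{\aleph_0}=\ka$.
\item For some free ultrafilter $\UU$ on $\om$, the $\R$-algebra of finite elements of $\R^\om/\UU$ embeds in $A^\#$.
\end{enumerate}
\end{thm}

The ground model is arbitrary. If it satisfies GCH, then $\ka$ can be any cardinal of uncountable cofinality.

\begin{cor}
In the above extension, for every infinite compact Hausdorff space $X$, there is a discontinuous homomorphism from $C(X)$ into a separable commutative Banach algebra.
\end{cor}
\begin{proof}
Let $\Phi$ be the embedding in (2). Choose disjointly supported continuous $f_n\colon X\to[0,1]$ and points $x_n$ with $f_n(x_n)=1$. On real-valued functions, define $\Psi(f)=\Phi((f(x_n))_{n<\om}/\UU)$. Then $\Psi$ vanishes at every $f_n$ but not at $\sum_n2^{-n}f_n$. For complex scalars, complexify $\Psi$.
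\end{proof}

\subsection{Chains versus commuting families}
The plan of the proof has a parallel in Milovich \cite{milovich}. That paper takes properties of Boolean algebras defined by well-ordered chains, such as tight $\ka$-filteredness, and recasts them in terms of unordered families of small subalgebras. Members of the family must \emph{commute}, that is, be independent conditionally on their overlaps. (For pairs, this notion is due to \v S\v cepin and to Heindorf and Shapiro \cite{hs}.) Milovich shows that the number of members that must commute at once, if a chain is to be recovered, grows with the size of the algebra. He also matches this hierarchy with team versions of the open-open game of Daniels, Kunen, and Zhou \cite{dkz}.

The constructions under CH extend a homomorphism along a chain of subfields, each step filling a countably generated cut. We give up the chain and keep a commuting family. We prove commutation only for pairs (Theorem~\ref{commute}), which is the bottom of Milovich's hierarchy and is not expected to yield a chain. It does yield a club of countable complete suborders, which is what a team of size one needs, and this is enough to add the homomorphism by forcing.

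Several ideas are borrowed. Extending homomorphisms into radical Banach algebras by means of approximate identities and the Mittag-Leffler theorem is Esterle's method \cite{esterle,esterlesep}, and our set $\Lambda$ is modeled on his work. The case analysis in Lemma~\ref{onestep} is the classical one for simple extensions of valued fields \cite{kapval}. Generically embedding a saturated structure goes back to Laver's work on linear orders \cite{laver}. The proof of Lemma~\ref{nocuts} adapts the argument that strongly proper posets have the approximation property \cite{mitchell}.

\subsection{Countably generated types}
Fields denoted by $F$, $R$, or $N$, with or without decorations, are real closed. Given a subfield $R$ and a subset $X$ of $F$, let $R\gen{X}$ be the least real closed subfield containing both.

We use quantifier elimination and its standard consequences \cite{vdd}. In particular, an $R$-definable set makes sense in every real closed extension of $R$, inclusions between such sets are absolute, and the elements of $R\gen{\bar x}$ are the values at $\bar x$ of $R$-definable functions.

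\begin{defn}\
\begin{itemize}
\item A \emph{cut} of $F$ is a partition $(C^-,C^+)$ of $F$ with $C^-<C^+$. Either side may be empty. The cut is \emph{$\ka$-generated} if $C^-$ has a cofinal subset and $C^+$ has a coinitial subset, each of size at most $\ka$. For $\ka=\aleph_0$ we say \emph{countably generated}.
\item A family $\mathcal K$ of $R$-definable sets containing a finite tuple $\bar x$ \emph{generates the type} of $\bar x$ over $R$ if every $R$-definable set containing $\bar x$ includes a member of $\mathcal K$.
\item Write $R\les F$ if $R\subset F$ and the type over $R$ of every finite tuple from $F$ is generated by a countable family.
\end{itemize}
\end{defn}

By o-minimality, a real closed field is $\ka^+$-saturated iff it has no $\ka$-generated cut.

\begin{lem}\label{sigmabasic}\
\begin{enumerate}
\item If $y\notin F$, then $F\les F\gen{y}$ iff the cut of $y$ in $F$ is countably generated.
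\item If $R\les F$ and $X\subset F$ is countable, then $R\gen{X}\les F$.
\item If $R\les F\les F'$, then $R\les F'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Intervals generate the type of $y$. Their images under a definable map $g$ generate the type of $g(y)$.

(2) Fix $\bar y$ from $F$. For each finite $\bar x$ from $X$, take a countable generating family for $(\bar x,\bar y)$ over $R$, and take the fibers of its members over $\bar x$. Together these fibers generate the type of $\bar y$ over $R\gen{X}$.

(3) Let the type of $\bar y$ over $F$ be generated by sets $D_n(\bar a_n)$, where $\bar a_n$ is from $F$ and $D_n$ is parameter-free. Let the type of $\bar a_n$ over $R$ be generated by sets $E_{n,m}$. An $R$-definable $D\ni\bar y$ includes some $D_n(\bar a_n)$, so $\{\bar a\mid D_n(\bar a)\subset D\}$ includes some $E_{n,m}$. Hence, the $R$-definable sets $\bigcup\{D_n(\bar a)\mid\bar a\in E_{n,m}\}$ generate the type of $\bar y$ over $R$.
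\end{proof}

Forcing adds reals, so we must keep track of coefficient fields.

\begin{defn}
Say that $R$ is \emph{based on} $k$ if $k$ is a common subfield of $R$ and $\R$ and $\st[\OO_R]=k$.
\end{defn}

In this situation $k$ is real closed, so $R$ and $\R$ can be amalgamated over $k$. Whenever a field contains both $R$ and a subfield of $\R$ extending $k$, the two copies of $k$ are understood to coincide.

\begin{lem}\label{reals}
Suppose that $R$ is based on $k$ and $R\subset F$.
\begin{enumerate}
\item If $F$ contains a subfield $k'$ of $\R$ extending $k$, and $\bar c$ is a tuple from $k'$ algebraically independent over $k$, then rational boxes generate the type of $\bar c$ over $R$.
\item If $\R\subset F$, then $R\les R\gen{\R}$.
\item If $\R\subset F$ and $R\les F$, then $R\gen{\R}\les F$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Divide a nonzero polynomial $P$ over $R$ by a coefficient of greatest absolute value. The standard part of the result is a nonzero polynomial over $k$, so it is bounded away from $0$ on some rational box around $\bar c$. Therefore, $P$ has constant sign on that box. Now apply quantifier elimination.

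(2) Every finite tuple from $R\gen{\R}$ is an $R$-definable function of a tuple as in (1).

(3) Fix $\bar x$ from $F$. Elements with algebraically independent standard parts over $k$ are algebraically independent over $R$. So, closing off in $\om$ steps, we find a countable $C\subset\R$ such that $R\gen{C,\bar x}$ is based on $k\gen{C}$.

An $R\gen{\R}$-definable set $D\ni\bar x$ is defined by some $\theta(\bar z,\bar c)$, where $\theta$ is over $R\gen{C}$ and $\bar c$ is a tuple of reals algebraically independent over $k\gen{C}$. By (1), applied to $R\gen{C,\bar x}$, there is a rational box $Q\ni\bar c$ such that $\theta(\bar x,\bar y)$ holds for all $\bar y\in Q$. Thus, $D$ includes the $R\gen{C}$-definable set $\{\bar z\mid\forall\bar y\in Q\ \theta(\bar z,\bar y)\}$, which contains $\bar x$. Lemma~\ref{sigmabasic}(2) finishes the proof.
\end{proof}

\section{Commuting spaces of homomorphisms}\label{sechom}

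\subsection{The Volterra algebra}
The algebra $A$ is separable and commutative, and all its elements are quasinilpotent. The functions $\pi_n=n1_{[0,1/n]}$ form an approximate identity of norm $1$. (See \cite{dalesbook}.)

A real power series that converges near $0$ therefore converges absolutely at every tuple from $A$. In particular, $A^\#$ is a local ring with maximal ideal $A$, and
\[\U=\{r+a\mid r>0,\ a\in A\}=\exp[A^\#]\]
is a divisible multiplicative group.

\begin{defn}
Let $\Lambda$ be the set of $x\in A$ for which there are $g_n\in\U$ such that $g_n\to x$, $\limsup_n\|xg_n^{-1}\|\leq1$, and $xg_n^{-1}a\to a$ for all $a\in A$.
\end{defn}

Fix a dense sequence $(a_j)_{j<\om}$ in $A$. Then $\Lambda=\bigcap_{m\geq1}\Lambda_m$, where $\Lambda_m$ is the open set of those $x\in A$ for which some $g\in\U$ satisfies
\begin{equation}\label{lambdam}
\|g-x\|<\tfrac1m,\qquad\|xg^{-1}\|<1+\tfrac1m,\qquad\|xg^{-1}a_j-a_j\|<\tfrac1m\quad(j<m).
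\end{equation}

\begin{lem}\label{volterra}\
\begin{enumerate}
\item $\Lambda$ is a dense $G_\delta$ subset of $A$, and $\Lambda\Lambda\cup\U\Lambda\subset\Lambda$.
\item If $x\in\Lambda$, then $xA$ and $x\U$ are dense in $A$. In particular, $x\neq0$.
\item For each $l\geq1$, the set $\{x^l\mid x\in\Lambda\}$ is dense in $A$.
\item If a monic polynomial over $A^\#$ reduces modulo $A$ to a polynomial with a simple root $r\in\R$, then it has a unique root in $r+A$. Among polynomials with the same reduction, this root depends continuously on the coefficients.
\end{enumerate}
\end{lem}
\begin{proof}
Given $a\in A$ and $\delta>0$, let $g=\delta+a$. For each $l\geq1$, we have $\limsup_n\|g\pi_n^l-a\|\leq\delta$.

If $2\delta<1/m$ and $n$ is large, then $x=g\pi_n$ and $g$ satisfy \eqref{lambdam}. So each $\Lambda_m$ is dense, and hence so is $\Lambda$. The closure properties in (1) follow by multiplying witnessing sequences.

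Since $g\pi_n^l=(g^{1/l}\pi_n)^l$, the $l$th powers of elements of $A$ are dense. Then (3) follows from the density of $\Lambda$.

For (2), note that $xg_n^{-1}a\in xA$ and that $A$ lies in the closure of $\U$.

For (4), a simple root is an analytic function of the coefficients, and substituting into its power series gives a root in $r+A$. If $P(x)=P(y)=0$ with $x,y\in r+A$, then $0=P(x)-P(y)$ is $x-y$ times a unit, so $x=y$. Since $P'(x)$ is invertible, the implicit function theorem gives continuity.
\end{proof}

\subsection{Good homomorphisms}
\begin{defn}
Given $F$ based on $k$, a \emph{good homomorphism on $F$} is a unital $k$-algebra homomorphism $\vp\colon\OO_F\to A^\#$ that maps every positive infinitesimal into $\Lambda$.

If $\R\subset F$, then $\HH(F)$ is the set of good homomorphisms on $F$, with the topology of pointwise convergence. We abbreviate $\psi\restrict\OO_F$ by $\psi\restrict F$.
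\end{defn}

A good homomorphism is injective, and it maps positive units into $\U$.

We need the following standard facts \cite{ep,raynaud}.
\begin{itemize}
\item The ring $\OO_F$ of a real closed field is henselian.
\item A henselian valued field with real closed residue field and divisible value group is real closed.
\item The henselization of a valued field has the same value group and residue field, and its valuation ring is the henselization of the original valuation ring as a local ring.
\item A local homomorphism from a local ring to a henselian local ring extends uniquely to a local homomorphism on the henselization.
\end{itemize}

\begin{lem}\label{hensel}
Suppose that $\R\subset F$ and that $B$ is an $\R$-subalgebra of $\OO_F$ with fraction field $L$. Let $\nn=B\cap\mm_F$. Assume that $F$ is algebraic over $L$, that $v[L^\times]$ is divisible, and that $L\cap\OO_F$ is the localization $B_\nn$.
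\begin{enumerate}
\item $v[F^\times]=v[L^\times]$.
\item Each $\R$-algebra homomorphism $B\to A^\#$ that maps $\nn$ into $A$ extends uniquely to a local homomorphism $\OO_F\to A^\#$.
\item On $\HH(F)$, pointwise convergence on $B$ and pointwise convergence on $\OO_F$ give the same topology.
\end{enumerate}
\end{lem}
\begin{proof}
The henselization of $L$ inside $F$ is real closed, so it equals $F$. Thus, $\OO_F$ is the henselization of $B_\nn$. Since $A^\#$ is henselian by Lemma~\ref{volterra}(4), we have (1) and (2).

For (3), let $S$ be the set of $x\in\OO_F$ such that $\vp\mapsto\vp(x)$ is continuous for the topology of pointwise convergence on $B$. Then $S$ is a subring containing $B$, and it contains the inverse of each of its members that is a unit of $\OO_F$. By Lemma~\ref{volterra}(4), it is a henselian local ring. So the inclusion $B_\nn\subset S$ extends to a local homomorphism $\OO_F\to S$. By uniqueness, this is the identity map.
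\end{proof}

\begin{lem}\label{scalars}
If $R$ is based on $k$, then every good homomorphism $\vp$ on $R$ extends to a member of $\HH(R\gen{\R})$.
\end{lem}
\begin{proof}
Let $B$ be the $\R$-span of $\OO_R$. Consider $x=\sum_ic_ir_i$, where the reals $c_i$ are linearly independent over $k$ and the $r_i\in R$ are not all $0$. Let $r$ be an $r_i$ of greatest absolute value. Then $x/r\in B$ and
\[\st(x/r)=\sum_ic_i\st(r_i/r)\neq0.\]
This shows that $B\cong\R\otimes_k\OO_R$ and that Lemma~\ref{hensel} applies, with $v[L^\times]=v[R^\times]$.

Extend $\vp$ linearly to $B$ and then to the finite elements of $R\gen{\R}$. The result is good because every positive infinitesimal of $R\gen{\R}$ is a positive unit times a positive infinitesimal of $R$.
\end{proof}

\begin{defn}
Given $\vp\in\HH(F)$ and positive $z,z'\in\mm_F$, let
\[\Omega_\vp(z,z')=\{(g\vp(z),g^{-1}\vp(z'))\mid g\in\U\}\subset\Lambda^2.\]
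For positive $e\in\mm_F$, let $X_\vp(e)$ be the closure of $\Omega_\vp(\sqrt e,\sqrt e)$ in $A^2$.
\end{defn}

Note that $X_\vp(e)$ does not change when $\vp$ is extended to a larger field, and that each $(\alpha,\beta)\in X_\vp(e)$ satisfies $\alpha\beta=\vp(e)$.

\begin{lem}\label{orbit}
If $z,z'\in\mm_F$ are positive and $zz'=e$, then $\Omega_\vp(z,z')$ is a dense subset of $X_\vp(e)$. This remains true if $g$ is restricted to $1+A$.
\end{lem}
\begin{proof}
Any two factorizations of $e$ into positive infinitesimals can be written as $(y,xy')$ and $(xy,y')$, with $x\in\OO_F$ positive. If $x$ is a unit, then the two orbits are equal.

Otherwise, let $(g_n)_n$ witness $\vp(x)\in\Lambda$. Then
\begin{align*}
(g_n\vp(y),\ g_n^{-1}\vp(xy'))&\to(\vp(xy),\ \vp(y')),\\
(g_n^{-1}\vp(xy),\ g_n\vp(y'))&\to(\vp(y),\ \vp(xy')).
\end{align*}
Orbit closures are invariant under $\U$, so the two orbits have the same closure.

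For the last claim, observe that $\exp(r\pi_n)\in1+A$ and that $\exp(r\pi_n)a\to\exp(r)a$ for all $r\in\R$ and $a\in A$.
\end{proof}

\subsection{Adjoining one element}
\begin{defn}
Suppose that $\R\subset F\subset F'$ and that $F'$ has transcendence degree $1$ over $F$. Let $\vp\in\HH(F)$. A \emph{coordinate} $c$ of $F'$ over $F$, and its \emph{range} $X_\vp(c)$, are of one of two kinds.
\begin{itemize}
\item A \emph{disc coordinate} is an element $u\in\mm_{F'}\setminus F$. Its range is $A$.
\item An \emph{annulus coordinate} is a pair $(z,z')$ of positive elements of $\mm_{F'}\setminus F$ such that $e=zz'\in F$. Its range is $X_\vp(e)$.
\end{itemize}
\end{defn}

We will use the Mittag-Leffler theorem in the following form \cite[Appendix A.1]{dalesbook}. Given nonempty completely metrizable spaces $Y_n$ and continuous maps $Y_{n+1}\to Y_n$ with dense images, the projection from the inverse limit to $Y_0$ has dense image.

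\begin{lem}\label{onestep}
Suppose that $\R\subset F\les F'$ and that $F'$ has transcendence degree $1$ over $F$.
\begin{enumerate}
\item There are coordinates $c_n$, for $n<\om$, such that the sets
\[\{\psi\in\HH(F')\mid\psi\restrict F\in O\text{ and }\psi(c_n)\in O'\},\]
with $O$ open in $\HH(F)$ and $O'$ open in $A$ or $A^2$, form a base of $\HH(F')$.
\item For every coordinate $c$ and every $\vp\in\HH(F)$, the set
\[\{\psi(c)\mid\vp\subset\psi\in\HH(F')\}\]
is a dense subset of $X_\vp(c)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Gamma=v[F^\times]$. Disc coordinates exist because $\R\subset F$. Each has the form $d\pm t$, where $d\in\mm_F$ and $t\in\mm_{F'}\setminus F$ satisfies one of the following.
\begin{itemize}
\item[(I)] $v(t-b)\in\Gamma$ for all $b\in F$.
\item[(II)] $t>0$ and $v(t)\notin\Gamma$.
\end{itemize}
Given such a $t$, its cut in $F$ is countably generated. We will define coordinates $c_n$ such that the rings $\OO_F[c_n]$ increase and their union $B$ satisfies the hypotheses of Lemma~\ref{hensel}. Put $\nn=B\cap\mm_{F'}$.

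\emph{Case (I).} Since $\R\subset F$, the set $\{v(t-b)\mid b\in F\}$ has no maximum. Since the cut of $t$ is countably generated, this set has a strictly increasing cofinal sequence $(v(t-b_n))_{n<\om}$ with $b_0=0$. Let $s_0=1$, and choose positive $s_{n+1}\in F$ with $v(s_{n+1})=v(t-b_n)$. Define $c_n=u_n=(t-b_n)/s_n$. Then $u_0=t$, each $u_n$ is infinitesimal, and
\begin{equation}\label{discstep}
u_n=d_n+p_nu_{n+1}\qquad\text{for some $d_n\in\mm_F$ and positive $p_n\in\mm_F$.}
\end{equation}

Given $b\in F$, choose $n$ with $v(s_n)>v(t-b)$. Then $v(b_n-b)=v(t-b)$, so
\[t-b=(b_n-b)\Bigl(1+\frac{s_n}{b_n-b}\,u_n\Bigr)=r(1+m)\]
with $r\in F^\times$ and $m\in\nn$. For any $b'\in F$, we also have
\[(t-b)^2+b'^2=(r^2+b'^2)\Bigl(1+\frac{r^2}{r^2+b'^2}(2m+m^2)\Bigr).\]
Polynomials over $F$ split into linear and quadratic factors, so every nonzero element of $F[t]$ lies in $F^\times(1+\nn)$. Hence, Lemma~\ref{hensel} applies, with $L=F(t)$ and value group $\Gamma$.

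\emph{Case (II).} Choose positive $a_n\in F$, with $a_0=1$, whose values are nondecreasing and cofinal in $\{\gamma\in\Gamma\mid\gamma<v(t)\}$.

If $\{\gamma\in\Gamma\mid\gamma>v(t)\}$ is nonempty, call the case \emph{two-sided}, and choose positive $b_n\in F$ whose values are nonincreasing and coinitial in this set. The element $b_0$ may be any positive element of $F$ with $v(b_0)>v(t)$. Define
\[z_n=(t/a_n)^{1/n!},\qquad z_n'=(b_n/t)^{1/n!},\qquad e_n=z_nz_n'\in F.\]
Let $c_n=(z_n,z_n')$ in the two-sided case. Otherwise, let $c_n=z_n$ and ignore all primed objects. Then $z_0=t$ and
\begin{equation}\label{annstep}
z_n=p_nz_{n+1}^{n+1},\qquad z_n'=p_n'(z_{n+1}')^{n+1}\qquad\text{for some positive $p_n,p_n'\in\OO_F$.}
\end{equation}

Call $at^q$ a \emph{monomial} if $a\in F^\times$ and $q$ is rational. Suppose that $at^q$ is infinitesimal. If $q>0$, then $-v(a)/q<v(t)$, so for all large $n$ we have
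\[at^q=(aa_n^q)z_n^{q\cdot n!}\qquad\text{with }aa_n^q\in\OO_F.\]
If $q<0$, then the case is two-sided and, in the same way, $at^q$ is an element of $\OO_F$ times a positive integer power of some $z_n'$. Thus, all finite monomials lie in $B$.

Monomials with distinct exponents have distinct values. So a nonzero sum of monomials is a monomial times an element of $1+\nn$. Hence, Lemma~\ref{hensel} applies, with $L$ generated by the monomials and value group $\Gamma+\QQ v(t)$.

\emph{Proof of (1).} In either case, a finite subset of $B$ lies in a single $\OO_F[c_n]$. So (1) follows from Lemma~\ref{hensel}(3).

\emph{Extending $\vp$.} Define completely metrizable spaces $Y_n$ as follows.
\begin{itemize}
\item In Case (I), let $Y_n=A$.
\item In the two-sided Case (II), let $Y_n=X_\vp(e_n)\cap\Lambda^2$.
\item In the remaining Case (II), let $Y_n=\Lambda$.
\end{itemize}
Applying $\vp$ to the coefficients of \eqref{discstep} or \eqref{annstep} gives a continuous map $f_n$ on $Y_{n+1}$. We claim that it maps onto a dense subset of $Y_n$. In the first and third cases, this follows from Lemma~\ref{volterra}. In the two-sided case, let $w=\sqrt{e_{n+1}}$. Since $\U$ is divisible, $f_n$ maps $\Omega_\vp(w,w)$ onto $\Omega_\vp(p_nw^{n+1},p_n'w^{n+1})$, which is dense in $X_\vp(e_n)$ by Lemma~\ref{orbit}. The claim follows by continuity and Lemma~\ref{volterra}(1).

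Each $\OO_F[c_n]$ is either a polynomial ring over $\OO_F$ or a copy of $\OO_F[Z,Z']/(ZZ'-e_n)$. Indeed, the latter is spanned by the powers of $Z$ and of $Z'$, and their images are linearly independent over $F$. So each point $(y_n)_n$ of the inverse limit defines an extension of $\vp$ to $B$ that sends $c_n$ to $y_n$. By Lemma~\ref{hensel}, this extends to a local homomorphism $\psi$ on $\OO_{F'}$.

Every positive infinitesimal of $F'$ is a positive unit times either a positive infinitesimal of $F$ or, in Case (II), a positive infinitesimal monomial. By our description of such monomials and Lemma~\ref{volterra}(1), $\psi$ is good. By the Mittag-Leffler theorem, the values $\psi(c_0)$ obtained in this way are dense in $Y_0$.

\emph{Proof of (2).} The possible values of $\psi(t)$ are dense in $A$ in every case. (In the two-sided case, use the density of $\vp(\sqrt{e_0})\U$.) This proves (2) for disc coordinates.

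Let $c=(z,z')$ be an annulus coordinate with $zz'=e$. Lemma~\ref{orbit}, applied in $F'$, shows that $\psi(c)\in X_\vp(e)$ for every good $\psi\supset\vp$. If $v(z)\notin\Gamma$, then apply Case (II) with $t=z$ and $b_0=e$, so that $c_0=c$. If $v(z)\in\Gamma$, then $z=y(1+u)$ for some positive $y\in\mm_F$ and some disc coordinate $u$. In that case,
\[\psi(c)=(g\vp(y),\ g^{-1}\vp(e/y))\qquad\text{where }g=1+\psi(u).\]
The possible values of $g$ are dense in $1+A$, so Lemma~\ref{orbit} completes the proof.
\end{proof}

\begin{cor}\label{open}
If $\R\subset F\les F'$ and $F'$ has finite transcendence degree over $F$, then the restriction map $\HH(F')\to\HH(F)$ is an open continuous surjection with second countable fibers.
\end{cor}
\begin{proof}
Suppose first that the degree is $1$. Surjectivity follows from Lemma~\ref{onestep}(2). So does the fact that the image of a basic open set from Lemma~\ref{onestep}(1) is
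\[\{\vp\in O\mid O'\cap X_\vp(c_n)\neq\varnothing\}.\]
This set is open because $(g\vp(\sqrt e),g^{-1}\vp(\sqrt e))$ is continuous in $\vp$ for each fixed $g$ and $e$.

In general, Lemma~\ref{sigmabasic}(2) splits the extension into finitely many steps of degree $1$, and we compose. By Lemma~\ref{onestep}(1), the topology of $\HH(F')$ is that of pointwise convergence on $\OO_F$ together with a countable set. So the fibers are second countable.
\end{proof}

\subsection{Commuting pairs of subfields}
The following is an approximate form of the multisurjectivity of \cite{milovich}.

\begin{defn}
Let $F_1$ and $F_2$ be subfields of a common field, both containing a field $F_0\supset\R$. Say that $(F_1,F_2)$ \emph{commutes over} $F_0$ if the following holds. Whenever $\vp_1\in\HH(F_1)$, $O\subset\HH(F_2)$ is open, and some member of $O$ agrees with $\vp_1$ on $F_0$, there is $\psi\in\HH(F_1\gen{F_2})$ such that $\psi\restrict F_1=\vp_1$ and $\psi\restrict F_2\in O$.
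\end{defn}

\begin{thm}\label{commute}
Suppose that $\R\subset F_0\les F_1\gen{F_2}$ and that $F_1$ and $F_2$ are extensions of $F_0$ of finite transcendence degree, algebraically independent over $F_0$. Then $(F_1,F_2)$ commutes over $F_0$.
\end{thm}
\begin{proof}
By Lemma~\ref{sigmabasic}(2), every inclusion between intermediate fields is an instance of $\les$. We induct on the transcendence degree of $F_2$ over $F_0$. Degree $0$ is trivial.

Otherwise, choose $F$ between $F_0$ and $F_2$ such that $F_2$ has degree $1$ over $F$, and let $F^*=F_1\gen{F}$. Given $\vp_1$ and $O$, the image of $O$ in $\HH(F)$ is open by Corollary~\ref{open}. By induction, $\vp_1$ extends to some $\vp^*\in\HH(F^*)$ such that $\vp=\vp^*\restrict F$ lies in this image.

By Lemma~\ref{onestep}, there are a coordinate $c$ of $F_2$ over $F$ and an open set $O'$ meeting $X_\vp(c)$ such that every good extension of $\vp$ to $F_2$ that sends $c$ into $O'$ belongs to $O$.

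By algebraic independence, $F_2\cap F^*=F$. Therefore, $c$ is also a coordinate of $F_1\gen{F_2}$ over $F^*$, and $X_{\vp^*}(c)=X_\vp(c)$. By Lemma~\ref{onestep}(2), $\vp^*$ has a good extension $\psi$ with $\psi(c)\in O'$.
\end{proof}

\section{I-favorable posets}\label{secforce}

\subsection{Reductions}
Below, $M\prec H(\chi)$ always refers to a sufficiently large regular cardinal $\chi$.

\begin{defn}\
\begin{itemize}
\item Given a poset $\PP\in M\prec H(\chi)$, a \emph{reduction} of $p\in\PP$ to $M$ is a condition $r\in\PP\cap M$ such that every $r'\leq r$ in $M$ is compatible with $p$.
\item $\PP$ is \emph{I-favorable} if every condition has a reduction to every countable $M\prec H(\chi)$ that contains $\PP$.
\end{itemize}
\end{defn}

Equivalently, $\PP$ has a club of countable complete suborders. Hence, it suffices to consider models $M$ that contain any fixed additional parameters. The name refers to the open-open game; see \cite{dkz,bjz} and \cite[Section 3]{milovich}. The next lemma collects standard facts.

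\begin{lem}\label{iterate}
I-favorable posets are ccc. The class of I-favorable posets is closed under restriction below a condition and under finite support iterations of countable length.
\end{lem}
\begin{proof}
Let $D\in M$ be a maximal antichain, with $M$ countable. A reduction of $p\in D$ has an extension in $M$ that lies below some $p'\in D\cap M$. Then $p=p'$. So $D\subset M$, and the poset is ccc.

If $p\leq p_0\in M$, then any reduction of $p$ is compatible with $p_0$, and a common extension in $M$ is again a reduction of $p$. This handles restriction.

Given $(p,\dot q)\in\PP*\dot\QQ$, choose $p'\leq p$ and a name $\dot s\in M$ for an element of $\dot\QQ$ such that $p'$ forces $\dot s$ to be a reduction of $\dot q$ to $M[\dot G]$. If $r$ is a reduction of $p'$, then $(r,\dot s)$ is a reduction of $(p,\dot q)$.

At a countable limit $\xi\in M$, each condition belongs to some $\PP_\eta$ with $\eta\in\xi\subset M$. Its reduction in $\PP_\eta$ is also a reduction in $\PP_\xi$.
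\end{proof}

\subsection{Forcing a good homomorphism}
In every model, $A$ is the completion of the same countable normed ring, namely the polynomials with rational coefficients. So the $A^\#$ of an inner model is a dense subring of the $A^\#$ of an outer model. A sequence witnessing $x\in\Lambda$ remains a witness in the outer model. Therefore, good homomorphisms remain good, although a field that contained $\R$ is now only based on the old reals. The relation $\les$ also persists.

\begin{defn}
Suppose that $\R\subset R\les R'$ and $\vp\in\HH(R)$.
\begin{itemize}
\item Call $F$ \emph{small} if $R\subset F\subset R'$ and $F$ has finite transcendence degree over $R$. For such $F$, let $\HH_\vp(F)=\{\psi\in\HH(F)\mid\vp\subset\psi\}$.
\item Let $\QQ(\vp,R')$ consist of all pairs $(F,O)$ such that $F$ is small and $O$ is a nonempty open subset of $\HH_\vp(F)$.
\item Let $(F',O')\leq(F,O)$ iff $F\subset F'$ and $\psi\restrict F\in O$ for all $\psi\in O'$.
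\end{itemize}
\end{defn}

By Corollary~\ref{open}, the spaces $\HH_\vp(F)$ are nonempty and second countable, and the restriction maps between them are open surjections. In particular, any condition can be extended to any larger small field by taking a preimage.

\begin{thm}\label{forcehom}
The poset $\QQ(\vp,R')$ is I-favorable, and it forces that $\vp$ extends to a good homomorphism on $R'$.
\end{thm}
\begin{proof}
Let $M\prec H(\chi)$ be countable and contain $\vp$, $R$, and $R'$. Given a condition $(F,O)$, choose a small $F_0\in M$ that minimizes the transcendence degree of $F_0\gen{F}$ over $F_0$. After extending the condition, we may assume that $F_0\subset F$. By minimality, every small $F_1\in M$ containing $F_0$ is algebraically independent from $F$ over $F_0$.

The image of $O$ in $\HH_\vp(F_0)$ is open and nonempty. This space has a countable base in $M$, so the image includes a nonempty open $O_0\in M$. We claim that $(F_0,O_0)$ is a reduction of $(F,O)$.

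Suppose that $(F_1,O_1)\leq(F_0,O_0)$ is in $M$, and pick $\vp_1\in O_1$. Some member of $O$ agrees with $\vp_1$ on $F_0$. By Theorem~\ref{commute}, the open set
\[\{\psi\in\HH_\vp(F_1\gen{F})\mid\psi\restrict F_1\in O_1\text{ and }\psi\restrict F\in O\}\]
is nonempty. It gives a common extension of $(F_1,O_1)$ and $(F,O)$, proving the claim.

Now let $G$ be generic and $x\in\OO_{R'}$. By density, the sets $\{\psi(x)\mid\psi\in O\}$, for $(F,O)\in G$ with $x\in F$, form a Cauchy filter base. Let $\vp_G(x)$ be its limit in the $A^\#$ of $V[G]$. By continuity of the ring operations, $\vp_G$ is a homomorphism extending $\vp$.

Let $x$ be a positive infinitesimal and $m\geq1$. Every $\psi$ under consideration maps $x$ into $\Lambda_m$. So densely many conditions confine $\psi(x)$ to a ball on which \eqref{lambdam} holds for a single $g$ and with a uniform margin. Hence, $\vp_G(x)\in\Lambda_m$. Thus, $\vp_G$ is good.
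\end{proof}

\subsection{Cuts in I-favorable extensions}
Forcing destroys the saturation of a field. The next lemma will let us restore it without leaving the relation $\les$.

\begin{lem}\label{nocuts}
Suppose that $\ka$ is infinite, $R$ is $\ka^+$-saturated, and $\PP$ is I-favorable. Then $\PP$ forces the following: if $\bar x$ is a finite tuple and $R\les R\gen{\bar x}$, then every $\ka$-generated cut of $R\gen{\bar x}$ is countably generated.
\end{lem}
\begin{proof}
Suppose not. After restricting below a condition and using symmetry, we may assume that $\PP$ decides the length of $\bar x$ and forces that $(C^-,C^+)$ is a $\ka$-generated cut of $R\gen{\bar x}$ in which $C^-$ has no countable cofinal subset. By the ccc, the ground model contains:
\begin{itemize}
\item a countable family $\mathcal K$ of $R$-definable sets, forced to include a family generating the type of $\bar x$ over $R$;
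\item a set $T$ of at most $\ka$ many $R$-definable functions, whose values at $\bar x$ are forced to include a cofinal subset of $C^-$ and a coinitial subset of $C^+$.
\end{itemize}

Let $M\prec H(\chi)$ be countable and contain all these objects and names. There are a condition $q$, a parameter-free definable function $g$, and a tuple $\bar a$ from $R$ such that $q$ forces the following: $g(\bar a,\bar x)\in C^-$, and $g(\bar a,\bar x)>f(\bar x)$ for every $f\in T\cap M$ with $f(\bar x)\in C^-$. Let $r$ be a reduction of $q$ to $M$.

Define a set $\Sigma(\bar y)$ of formulas over $R$, indexed by $f\in T$, $D\in\mathcal K$, and a sign.
\begin{itemize}
\item Include $\exists\bar z\in D\ \ f(\bar z)<g(\bar y,\bar z)$ if some $r'\leq r$ forces that $\bar x\in D$ and $f(\bar x)\in C^-$.
\item Include $\exists\bar z\in D\ \ f(\bar z)>g(\bar y,\bar z)$ if some $r'\leq r$ forces that $\bar x\in D$ and $f(\bar x)\in C^+$.
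\end{itemize}
Then $\Sigma\in M$. For a formula of $\Sigma$ that lies in $M$, we can choose $f$, $D$, and $r'$ in $M$. A common extension of $r'$ and $q$ then forces that $\bar x$ witnesses the formula for $\bar y=\bar a$. By quantifier elimination, $\bar a$ satisfies the formula in $R$.

Thus, every finite subset of $\Sigma$ that belongs to $M$ is satisfiable in $R$. By elementarity, so is every finite subset of $\Sigma$. Since $|\Sigma|\leq\ka$, some $\bar b$ from $R$ satisfies all of $\Sigma$.

Take a generic filter containing $r$. Suppose that $f\in T$, $f(\bar x)\in C^-$, and $g(\bar b,\bar x)\leq f(\bar x)$. Then $g(\bar b,\bar z)\leq f(\bar z)$ holds throughout some $D\in\mathcal K$ that contains $\bar x$. This contradicts the formula of $\Sigma$ for $f$ and $D$. So $g(\bar b,\bar x)$ is strictly above a cofinal subset of $C^-$. Likewise, it is strictly below a coinitial subset of $C^+$. It therefore belongs to neither side of the cut, which is absurd.
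\end{proof}

\section{Proving the main theorem}\label{secmain}
Fix an infinite cardinal $\ka=\ka^{\aleph_0}$. Given an iteration $(\PP_\xi)_{\xi\leq\om_1}$ with generic filter $G$, write $G_\xi=G\cap\PP_\xi$ and $V_\xi=V[G_\xi]$.

\subsection{A tower of saturated fields}
\begin{lem}\label{tower}
There are a finite support iteration $(\PP_\xi,\dot\QQ_\xi)_{\xi<\om_1}$ of I-favorable posets and names for objects $R_\xi\in V_\xi$ and $\vp_\xi\in V_{\xi+1}$ such that the following are forced for all $\eta<\xi<\om_1$.
\begin{enumerate}
\item In $V_\xi$, the field $R_\xi$ is $\ka^+$-saturated and contains $\R$. (This includes $\xi=0$.)
\item In $V_\xi$, we have $R_\eta\les R_\xi$.
\item $\vp_\xi$ is a good homomorphism on $R_\xi$ (including $\xi=0$), and $\vp_\eta\subset\vp_\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
Work in $V_\xi$. If $\xi=0$, then let $R$ be the field of real algebraic numbers and $\vp$ its inclusion into $A^\#$. Otherwise, let $R=\bigcup_{\eta<\xi}R_\eta$ and $\vp=\bigcup_{\eta<\xi}\vp_\eta$. In the latter case, $R$ is based on $\bigcup_{\eta<\xi}\R^{V_\eta}$ and $R_\eta\les R$ for all $\eta<\xi$. In both cases, $\vp$ is good.

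\emph{Claim.} If $R\les F$ and $y$ realizes a $\ka$-generated cut $(C^-,C^+)$ of $F$, then $R\les F\gen{y}$.

If $\xi=0$, then $R$ is countable and there is nothing to prove. Let $\xi>0$. By Lemma~\ref{sigmabasic}, it suffices to show that, for each finite $\bar x$ from $F$, the cut of $y$ in $R\gen{\bar x}$ is countably generated. Since $\xi$ is countable, it is enough to show this for the cut of $y$ in $F'=R_\eta\gen{\bar x}$, for each $\eta<\xi$.

By Lemma~\ref{sigmabasic}, we have $R_\eta\les F$ and $F'\les F$. So we are done if some element of $F\setminus F'$ realizes the same cut of $F'$ as $y$. If none does, then $F'\cap C^-$ is cofinal in $C^-$ and $F'\cap C^+$ is coinitial in $C^+$. Hence, the cut of $y$ in $F'$ is $\ka$-generated. By Lemma~\ref{iterate}, $V_\xi$ is an I-favorable extension of $V_\eta$, where $R_\eta$ is $\ka^+$-saturated. Lemma~\ref{nocuts} now shows that the cut is countably generated. This proves the claim.

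By Lemma~\ref{reals}(2), we have $R\les R\gen{\R}$. Starting from $R\gen{\R}$, realize $\ka$-generated cuts one at a time, taking unions at limits. With the usual bookkeeping, a chain whose length has cofinality $\ka^+$ produces a $\ka^+$-saturated field $R_\xi$. By the claim, $R\les R_\xi$, which gives (2).

By Lemma~\ref{reals}(3), we also have $R\gen{\R}\les R_\xi$. Use Lemma~\ref{scalars} to extend $\vp$ to some $\vp^+\in\HH(R\gen{\R})$, and let $\QQ_\xi=\QQ(\vp^+,R_\xi)$. Theorem~\ref{forcehom} shows that $\QQ_\xi$ is I-favorable and provides $\vp_\xi$.
\end{proof}

\subsection{Catching the ultrapower}
The continuum of $V_{\om_1}$ is larger than $\ka$, so the saturation of the fields $R_\xi$ does not suffice to embed an ultrapower from that model. We embed the ultrapower of a smaller model instead.

\begin{thm}[Main Theorem repeated]
Some ccc poset forces that $2^{\aleph_0}=\ka$ and that, for some free ultrafilter $\UU$ on $\om$, the $\R$-algebra of finite elements of $\R^\om/\UU$ embeds in $A^\#$.
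\end{thm}
\begin{proof}
Let $\PP=\PP_{\om_1}$ be as in Lemma~\ref{tower}. It is ccc. Fix $\PP_\xi$-names for free ultrafilters $\UU_\xi\in V_\xi$ on $\om$ that increase with $\xi$.

By recursion on $\xi<\om_1$, we choose $M_\xi\prec H(\chi)$ and a $\PP_\xi$-name $\dot e_\xi$. First choose $M_\xi$ such that:
\begin{itemize}
\item $|M_\xi|=\ka$, $\ka\subset M_\xi$, and $M_\xi$ is closed under $\om$-sequences;
\item $M_\xi$ contains the iteration and the sequences of names for all the $R_\zeta$, $\vp_\zeta$, and $\UU_\zeta$;
\item $M_\eta,\dot e_\eta\in M_\xi$ for all $\eta<\xi$.
\end{itemize}
In $V_\xi$, define
\[S_\xi=\R^\om\cap M_\xi[G_\xi],\qquad k_\xi=\R\cap M_\xi[G_\xi],\qquad N_\xi=S_\xi/\UU_\xi.\]
By elementarity, $N_\xi$ is a real closed field based on $k_\xi$, and it has size at most $\ka$. For $\eta<\xi$, we identify $N_\eta$ with a subfield of $N_\xi$ in the natural way.

Next we find, in $V_\xi$, an embedding $e_\xi\colon N_\xi\to R_\xi$ that fixes $k_\xi$ pointwise and extends each earlier $e_\eta$. Let $N$, $k$, and $e$ be the unions of the earlier $N_\eta$, $k_\eta$, and $e_\eta$. (If $\xi=0$, use the real algebraic numbers and the identity map.) Both $N$ and $e[N]$ are based on $k$. By Lemma~\ref{reals}(1), sending a transcendence basis of $k_\xi$ over $k$ to itself extends $e$ to an embedding of $N\gen{k_\xi}$ into $R_\xi$. This embedding fixes $k_\xi$. Since $R_\xi$ is $\ka^+$-saturated in $V_\xi$, it extends further to $N_\xi$. Let $\dot e_\xi$ name the result.

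Let $M=\bigcup_{\xi<\om_1}M_\xi$. Then $M$ has size $\ka$ and is closed under $\om$-sequences. Every antichain of $\PP\cap M$ is countable and so belongs to $M$. By elementarity, $\PP\cap M$ is therefore a complete suborder of $\PP$. We show that it is the desired poset. Let $G$ be $\PP$-generic and $W=V[G\cap M]$. Every generic extension by $\PP\cap M$ arises in this way.

Use nice names for objects coded by reals. Such names are countable, so a nice $\PP$-name belongs to $M$ iff it is a $(\PP\cap M)$-name. Moreover, each such name is a $\PP_\xi$-name belonging to $M_\xi$ for all large $\xi$. Hence,
\[\R^\om\cap W=\bigcup_{\xi<\om_1}S_\xi.\]
For bounded $f\in S_\xi$, define
\[\Phi(f)=\vp_\xi(e_\xi(f/\UU_\xi)).\]
This does not depend on $\xi$. The map $\Phi$ is a unital homomorphism on the $\ell^\infty$ of $W$, and it is linear over the reals of $W$. Because $e_\xi$ and $\vp_\xi$ are injective, $\Phi(f)=0$ iff $f$ vanishes on a set in $\UU=W\cap\bigcup_\xi\UU_\xi$.

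We check that $\Phi\in W$. Given a nice $\PP_\xi$-name $\dot f\in M_\xi$ for a bounded sequence, the parameters $\dot f$, $\dot\UU_\xi$, $\dot e_\xi$, and $\dot\vp_\xi$ all belong to $M$. So $M$ contains a nice name for a code of $\Phi(f)$. In $V$, choose such a name for each pair $(\xi,\dot f)$. Evaluating these names by $G\cap M$ recovers $\Phi$. Thus, $\Phi\in W$, and it takes values in the $A^\#$ of $W$.

It follows that $\UU=\{Z\mid\Phi(1_Z)=1\}$ belongs to $W$, where it is a free ultrafilter. The finite elements of $\R^\om/\UU$ are the classes of the bounded sequences, so $\Phi$ induces the required embedding.

Finally, $\PP\cap M$ is ccc and has size at most $\ka=\ka^{\aleph_0}$, so $2^{\aleph_0}\leq\ka$ in $W$. The model $M_0$ contains $\ka$ distinct infinitesimals of $R_0$. Their images under $\vp_0$ are distinct elements of $A$ with names in $M$. So $2^{\aleph_0}\geq\ka$ in $W$.
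\end{proof}

\section{Questions}\label{secquestions}

Our poset is built for the purpose, and the proof does not settle the following.

\begin{question}
Does adding any number of Cohen reals to a model of CH produce a discontinuous homomorphism from $\ell^\infty$?
\end{question}

\begin{question}
Given $n\geq2$, for which pairs $R\les R'$ is $\QQ(\vp,R')$ I-favorable for team size $n$, in the sense of \cite{milovich}? By the results of that paper, team sizes greater than one are what separate our poset from a weakly projective one.
\end{question}

\begin{question}
Is a discontinuous homomorphism from $\ell^\infty$ consistent with Martin's Axiom and an arbitrarily large continuum? Lemma~\ref{nocuts} requires every iterand to be I-favorable, which rules out the usual iteration.
\end{question}

\begin{question}
Is it consistent with an arbitrarily large continuum that the finite elements of $\R^\om/\UU$ embed in a Banach algebra for every free ultrafilter $\UU$ on $\om$?
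\end{question}

\begin{thebibliography}{99}

\bibitem{bjz} B. Balcar, T. Jech, and J. Zapletal, \emph{Semi-Cohen Boolean algebras}, Ann. Pure Appl. Logic \textbf{87} (1997), 187--208.

\bibitem{dales} H. G. Dales, \emph{A discontinuous homomorphism from $C(X)$}, Amer. J. Math. \textbf{101} (1979), 647--734.

\bibitem{dalesbook} H. G. Dales, \emph{Banach Algebras and Automatic Continuity}, Oxford University Press, 2000.

\bibitem{dw} H. G. Dales and W. H. Woodin, \emph{An Introduction to Independence for Analysts}, Cambridge University Press, 1987.

\bibitem{dkz} P. Daniels, K. Kunen, and H. Zhou, \emph{On the open-open game}, Fund. Math. \textbf{145} (1994), 205--220.

\bibitem{vdd} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{dumas} B. A. Dumas, \emph{Discontinuous homomorphisms of $C(X)$ with $2^{\aleph_0}>\aleph_2$}, J. Symb. Log. \textbf{89} (2024).

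\bibitem{ep} A. J. Engler and A. Prestel, \emph{Valued Fields}, Springer, 2005.

\bibitem{esterle} J. Esterle, \emph{Injection de semi-groupes divisibles dans des alg\`ebres de convolution et construction d'homomorphismes discontinus de $C(K)$}, Proc. London Math. Soc. (3) \textbf{36} (1978), 59--85.

\bibitem{esterlesep} J. Esterle, \emph{Homomorphismes discontinus des alg\`ebres de Banach commutatives s\'eparables}, Studia Math. \textbf{66} (1979), 119--141.

\bibitem{hs} L. Heindorf and L. B. Shapiro, \emph{Nearly Projective Boolean Algebras}, Lecture Notes in Math. 1596, Springer, 1994.

\bibitem{kapval} I. Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. \textbf{9} (1942), 303--321.

\bibitem{kapnorm} I. Kaplansky, \emph{Normed algebras}, Duke Math. J. \textbf{16} (1949), 399--418.

\bibitem{laver} R. Laver, \emph{Linear orders in $(\omega)^\omega$ under eventual dominance}, Logic Colloquium '78, North-Holland, 1979, 299--302.

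\bibitem{milovich} D. Milovich, \emph{Team games, hypergraph spaces, and projective Boolean algebras}, arXiv preprint, 2016; revised 2022.

\bibitem{mitchell} W. J. Mitchell, \emph{On the Hamkins approximation property}, Ann. Pure Appl. Logic \textbf{144} (2006), 126--129.

\bibitem{raynaud} M. Raynaud, \emph{Anneaux locaux hens\'eliens}, Lecture Notes in Math. 169, Springer, 1970.

\bibitem{woodin} W. H. Woodin, \emph{A discontinuous homomorphism from $C(X)$ without CH}, J. London Math. Soc. (2) \textbf{48} (1993), 299--315.

\end{thebibliography}

\end{document}
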